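\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\Int}{\operatorname{int}}
\numberwithin{equation}{section}

\begin{document}

\title[Symplectic four-balls and closed four-manifolds]{Symplectic four-balls that embed in no closed symplectic four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a symplectic form on the compact four-ball that is not induced by any embedding into a closed symplectic four-manifold. Such a ball exists in the symplectisation of every overtwisted contact three-manifold. We also show that $\R^4$ carries a continuum of exotic symplectic forms that remain distinct when compared by embeddings of compact subsets up to rescaling, and that some exotic symplectic $\R^4$'s do embed in $S^2\times S^2$.
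\end{abstract}

\subjclass[2020]{Primary 53D35; Secondary 53D12, 57K43}
\keywords{Exotic symplectic structure, Lagrangian concordance, stabilised Legendrian knot, Luttinger surgery}

\maketitle

\section{Introduction and main results}

A basic way to study a compact symplectic four-manifold with boundary is to embed it in a closed one, where gauge theory and holomorphic curves are available. Eliashberg \cite{ElCaps} and Etnyre \cite{EtCaps} proved that this is possible whenever the boundary is weakly convex. Some hypothesis is necessary, since a closed overtwisted contact manifold is never a hypersurface of contact type in a closed symplectic four-manifold; see \cite{ABW}. That obstruction cannot occur inside a ball. There, by Stokes' theorem, every closed connected hypersurface of contact type is the convex boundary of the region it encloses, and is therefore tight. This leaves the local form of the capping problem: \emph{does every symplectic form on the compact four-ball come from an embedding into a closed symplectic four-manifold?}

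The question concerns \emph{exotic} forms, meaning those that admit no embedding into the standard $\R^4$. Gromov \cite{Gromov} found the first ones, by showing that the standard $\R^4$ contains no closed exact Lagrangian. Explicit examples were given by Bates--Peschke \cite{BP}, and examples with torus symmetry by Zung \cite{Zung} and Cieliebak--Volkov \cite[Section 7.5]{CV}. Casals \cite{Casals} proved that the symplectisation of an overtwisted $\R^3$ is exotic, by an argument that also excludes embeddings into exact fillings. Dimitroglou Rizell then constructed exact Lagrangian tori in overtwisted symplectisations \cite{DRExact}, and later knotted ones \cite{DRApprox}. The non-embedding results just mentioned all use exactness of the target, which fails for a closed manifold.

A second question left open by this work is how many exotic symplectic $\R^4$'s there are. Counting them up to symplectomorphism says little, because ellipsoids already give a continuum of non-exotic examples. We use instead the analogue of the relation by which Gompf \cite{Gompf} compares smooth structures. For symplectic manifolds of the same dimension, write
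\[
(V,\omega)\preceq (V',\omega')
\]
if every compact subset of $V$ has a neighbourhood that embeds symplectically in $(V',c\,\omega')$ for some $c>0$. The constant may depend on the subset. All non-empty open subsets of the standard $\R^4$ are equivalent under this relation, so it ignores size and shape.

We answer both questions.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item The symplectisation of every overtwisted contact three-manifold contains a smoothly embedded compact four-ball $B$ that has no symplectic embedding into any closed symplectic four-manifold.
\item There are symplectic manifolds $V_s$, $s\in[1,\infty)$, diffeomorphic to $\R^4$, such that $V_s\preceq V_t$ if and only if $s\le t$. None of them embeds in a closed symplectic four-manifold.
\item If $a<b<2a$, then the product of two spheres of areas $a$ and $b$ contains an open subset that is diffeomorphic to $\R^4$ and contains an exact Lagrangian torus. In particular, this subset is an exotic symplectic $\R^4$.
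\end{enumerate}
\end{theorem}

No assumption is made in Part (1) on the topology of the closed manifold or on the cohomology class of its symplectic form. Part (3) shows that Part (1) is strictly stronger than exoticness, and that the presence of an exact Lagrangian torus is not enough to prove it.

\begin{ex}
In cylindrical coordinates on $\R^3$, the contact form $\beta=\cos r\,dz+r\sin r\,d\phi$ is overtwisted. Hence every sufficiently large round ball in $(\R^4,d(e^t\beta))$, the example studied in \cite{Casals}, has the property in Part (1).
\end{ex}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item A contact structure on $\R^3$ is tight if and only if every compact subset of its symplectisation has a neighbourhood that embeds in a closed symplectic four-manifold.
\item The symplectic forms on $\R^4$ that embed in no closed symplectic four-manifold contain an open and dense set, for the topology of $C^\infty$-convergence on compact subsets.
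\end{enumerate}
\end{corollary}

\begin{remark}
By the capping theorem quoted above, the ball $B$ also embeds in no weak filling of a contact three-manifold. Our proof of Part (1) uses Seiberg--Witten invariants, so it is confined to dimension four. It gives no explicit bound on the size of $B$.
\end{remark}

To prove Part (1), we start with a standard Lagrangian torus that contains a long cylinder over a Legendrian knot. In an overtwisted manifold this knot is a stabilisation of arbitrarily high order, even in the complement of the rest of the corresponding slice of the torus. The approximation theorem of \cite{DRApprox} therefore lets us replace the cylinder by a knotted Lagrangian concordance. This way of knotting tori comes from \cite{DRApprox}, where the fundamental groups are computed for knotting along a contractible annulus. We knot along an essential annulus, so that the longitude of the knot appears in the peripheral subgroup of the torus. Luttinger surgery then creates a connected summand whose fundamental group has a non-trivial finite quotient, and an argument of Kotschick--Morgan--Taubes \cite{KMT} rules this out in a closed manifold. The use of surgery to exclude knotted Lagrangian tori goes back to Luttinger \cite{Luttinger}, who treated the standard $\R^4$.

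Part (2) adapts the periodic end argument that Taubes \cite{TaubesEnds} used for exotic smooth structures. Part (3) is a computation of flux in an almost toric fibration.

\section{Stabilisations and spun Lagrangian concordances}

The symplectisation of $(Y,\ker\alpha)$ is $(\R_t\times Y,d(e^t\alpha))$. A \emph{concordance} is a properly embedded annulus in $[t_-,t_+]\times Y$ that has one boundary circle in each end and is tangent to $\partial_t$ near its boundary. We call two concordances \emph{isotopic} if, after extension by trivial cylinders to a common interval, they are joined by a smooth family of concordances. The boundary knots may move in such a family.

For a Legendrian knot $\Lambda$, let $S^k(\Lambda)$ denote the result of $k$ positive and $k$ negative stabilisations. It is well defined up to Legendrian isotopy in a neighbourhood of $\Lambda$. If $\Lambda$ is null-homologous, then $\tb(S^k(\Lambda))=\tb(\Lambda)-2k$.

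\subsection{Flexibility of stabilised knots}
We use the following known results.

\begin{itemize}
\item[(i)] (Dimitroglou Rizell \cite[Theorem 1.1]{DRApprox}.) Suppose that a concordance between Legendrian knots $\Lambda_-$ and $\Lambda_+$ is totally real for a cylindrical compatible almost complex structure. Then, for some $k$, it is isotopic to a Lagrangian concordance from $S^k(\Lambda_-)$ to $S^k(\Lambda_+)$.

\item[(ii)] (Chantraine \cite{Chantraine}; Cornwell--Ng--Sivek \cite[Theorem 2.4]{CNS}.) A Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$ is isotopic to one between any Legendrian knots that are Legendrian isotopic to $\Lambda_-$ and $\Lambda_+$. It is also isotopic to one from $S^1(\Lambda_-)$ to $S^1(\Lambda_+)$. The latter is a satellite inside a standard neighbourhood of the given concordance. It has the same isotopy class because the pattern is smoothly isotopic to the core of the solid torus.

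\item[(iii)] (See \cite[Lemma 2.7]{DRExact} and \cite[Section 3.3]{DRApprox}.) If a Legendrian knot $\Lambda$ in a connected contact three-manifold is disjoint from an overtwisted disc, then for every $k$ it is Legendrian isotopic to $S^k(\Lambda_0)$ for some Legendrian knot $\Lambda_0$. The construction takes place near $\Lambda$, the disc and an arc joining them, so the manifold need not be closed.
\end{itemize}

\subsection{Spinning a knotted arc}
Equip $J^1S^1=S^1_\theta\times\R^2_{p,z}$ with the form $\alpha=dz-p\,d\theta$, and let $O=\{p=z=0\}$. Given a knot $K\subset S^3$, choose an arc $\kappa\subset[0,1]_t\times\R^2_{p,z}$ that equals $\{p=z=0\}$ near its ends and has $K$ tied into it. Then
\[
\Sigma_K=S^1_\theta\times\kappa\subset[0,1]\times J^1S^1
\]
is a concordance from $O$ to itself.

\begin{lemma}\label{spun}
For every knot $K$ and every integer $d\ge1$, there are a positive multiple $k$ of $d$ and a Lagrangian concordance from $S^k(O)$ to itself that is isotopic to $\Sigma_K$.
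\end{lemma}

\begin{proof}
Define a cylindrical compatible almost complex structure by $J\partial_t=\partial_z$ and $J(\partial_\theta+p\partial_z)=\partial_p$. Then $J\partial_\theta=\partial_p+p\partial_t$. The tangent planes of $\Sigma_K$ are spanned by $\partial_\theta$ and the tangent vector of $\kappa$. Hence $\Sigma_K$ is totally real provided that $\kappa$ is nowhere tangent to $\partial_p+p\partial_t$. This holds near the ends. It holds everywhere after a generic perturbation of the interior of $\kappa$, since tangency to a line field in three-space is a condition of codimension two.

Now apply (i). Then use (ii) to increase $k$ to a multiple of $d$ and to make the two ends equal.
\end{proof}

\section{Knotting a Lagrangian torus along an essential annulus}

Let $T$ be an oriented torus in $\R^4$, with open tubular neighbourhood $\nu$ and meridian $\mu$. We place the base point on $\partial\nu$, and use the same letters for elements of $\pi_1(\partial\nu)\cong\Z^3$ and for their images in $\pi_1(\R^4\setminus T)$. The linking number with $T$ is the unique homomorphism
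\[
\lk_T\colon\pi_1(\R^4\setminus T)\to\Z
\]
that sends $\mu$ to $1$.

\begin{proposition}\label{torus}
Let $(Y,\ker\beta)$ be an overtwisted contact manifold diffeomorphic to $\R^3$. There are a Lagrangian torus $T\subset\R\times Y\cong\R^4$, a non-trivial homomorphism $\rho$ from $\pi_1(\R^4\setminus T)$ to a finite group, and an element $x\in\pi_1(\partial\nu)$ such that
\[
\lk_T(x)=0\qquad\text{and}\qquad\rho(\mu x)=1.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the model.}
Let $K$ be a trefoil, with exterior $E_K$, group $G$, meridian $\mu$ and Seifert longitude $\ell$. One of the surgeries on $K$ with coefficient $\pm1$ is the Poincar\'e homology sphere. So, for a suitable orientation of $\ell$, there is a surjection
\[
\varphi\colon G\to F,\qquad\varphi(\mu\ell)=1,
\]
onto a group $F$ of order $120$.

Lemma \ref{spun} with $d=120$ gives a number $k$ and a Lagrangian concordance $L\subset[t_-,t_+]\times J^1S^1$ from $S^k(O)$ to itself. Put
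\[
N=S^1\times D,\qquad Q=[t_-,t_+]\times N,
\]
where $D\subset\R^2$ is a large disc centred at the origin. By isotopy extension, for $D$ large enough there is a diffeomorphism of $Q$ that preserves each end, is the identity near $[t_-,t_+]\times\partial N$, and takes $\Sigma_K$ to $L$. It identifies the exterior of $L$ in $Q$ with $S^1\times E_K$. The circle factor is represented by
\[
e=\{t_-\}\times S^1\times\{\mathrm{pt}\},\qquad\mathrm{pt}\in\partial D.
\]

\emph{Step 2: the torus.}
Choose an oriented Legendrian knot $\Lambda\subset Y$ disjoint from an overtwisted disc. Let $\phi^s$ be the Reeb flow of $\beta$. For small $\epsilon>0$, the set
\[
A=\bigcup_{0\le s\le\epsilon}\phi^s(\Lambda)
\]
is an embedded annulus disjoint from that disc. Write $\Lambda^+=\phi^\epsilon(\Lambda)$.

Apply (iii) in $Y\setminus\Lambda^+$. There $\Lambda$ is Legendrian isotopic to $S^k(\Lambda_0)$ for some $\Lambda_0$. The contactomorphisms $(\theta,p,z)\mapsto(\theta,\eta p,\eta z)$, $\eta>0$, shrink $N$ into any neighbourhood of $O$. The Legendrian neighbourhood theorem and contact isotopy extension therefore give a coorientation-preserving contact embedding
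\[
\iota\colon N\to Y\setminus\Lambda^+,\qquad\iota(S^k(O))=\Lambda.
\]
If $\iota^*\beta=\exp(g)\,\alpha$, then $(t,y)\mapsto(t-g(y),\iota(y))$ embeds $Q$ symplectically in $\R\times Y$. We identify $Q$ with its image, and choose $R$ with $Q\subset(-R,R)\times Y$.

Let $\gamma$ be a smooth embedded closed curve in $\R_t\times[0,\epsilon]_s$ whose part in $\{|t|\le R\}$ is $[-R,R]\times\{0,\epsilon\}$. Consider the embedded torus
\[
T_0=\{(t,\phi^s(y))\mid(t,s)\in\gamma,\ y\in\Lambda\}.
\]
The Liouville form restricts to $T_0$ as the pull-back of the one-form $\exp(t)\,ds$ on $\gamma$. This is closed, so $T_0$ is Lagrangian. Since $\iota(N)$ misses $\Lambda^+$, the intersection $T_0\cap Q$ is the trivial cylinder over $S^k(O)$. It agrees with $L$ near $\partial Q$. Hence
\[
T=(T_0\setminus Q)\cup L
\]
is an embedded Lagrangian torus. Orient $T$ and $T_0$ so that the meridian $\mu$ at the lower end of $L$ has linking number $1$ with both.

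\emph{Step 3: a linking number.}
We claim that
\begin{equation}\label{eq:j}
j:=\lk_{T_0}(e)=\pm2k.
\end{equation}
In the complement of $T_0$, the loop $e$ is homotopic to $\{0\}\times\bar e$, where $\bar e=\iota(S^1\times\{\mathrm{pt}\})$. Filling in $\gamma$ gives a solid torus bounded by $T_0$, which meets $\{0\}\times Y$ transversely in $A$. Thus
\[
j=\pm\bigl(\lk(\bar e,\Lambda)-\lk(\bar e,\Lambda^+)\bigr),
\]
with linking numbers taken in $Y$.

The knot $\Lambda$ is homologous to $\iota(O)$ in the interior of $\iota(N)$, and $\bar e$ is a push-off of $\iota(O)$ in the contact framing. So $\lk(\bar e,\Lambda)=\tb(\iota(O))=\tb(\Lambda)+2k$. On the other hand, $\bar e$ is homologous to $\Lambda$ in $\iota(N)\subset Y\setminus\Lambda^+$. So $\lk(\bar e,\Lambda^+)=\lk(\Lambda,\Lambda^+)=\tb(\Lambda)$. This proves \eqref{eq:j}. As $120$ divides $k$, we obtain $\varphi(\mu)^j=1$.

\emph{Step 4: the homomorphism.}
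The exterior of $T$ is the union of
\[
X_{\rm in}=Q\setminus\nu\cong S^1\times E_K
\qquad\text{and}\qquad
X_{\rm out}=\R^4\setminus(\nu\cup\Int Q).
\]
They meet in $P=\partial Q\setminus\nu$. This is the product of $S^1$ with a meridional annulus in $\partial E_K$, so $\pi_1(P)$ is generated by $e$ and $\mu$. Take the base point on $P\cap\partial\nu$ at the lower end of $L$. Note that $X_{\rm out}$ is disjoint from $T_0$.

Let $\operatorname{ab}\colon G\to\Z$ be the abelianisation with $\operatorname{ab}(\mu)=1$. Define homomorphisms to $F\times\Z$ by
\begin{align*}
e^n h&\longmapsto\bigl(\varphi(h),\ jn+\operatorname{ab}(h)\bigr)
&&\text{on }\pi_1(X_{\rm in})=\langle e\rangle\times G,\\
h&\longmapsto\bigl(\varphi(\mu),1\bigr)^{\lk_{T_0}(h)}
&&\text{on }\pi_1(X_{\rm out}).
\end{align*}
They agree on $\mu$, and by Step 3 they agree on $e$. By the van Kampen theorem they define a homomorphism
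\[
\psi\colon\pi_1(\R^4\setminus T)\to F\times\Z.
\]
Its first component $\rho$ is surjective. Its second component sends $\mu$ to $1$ and so equals $\lk_T$. By construction, $\psi(e)$ and the whole image of $\pi_1(X_{\rm out})$ lie in the cyclic group generated by $\psi(\mu)$.

\emph{Step 5: the peripheral element.}
Choose an arc $u\subset\partial\nu\cap X_{\rm in}$ from the base point to the upper end of $L$. The part of $T$ outside $Q$ is an annulus, so there is an arc $v\subset\partial\nu\cap X_{\rm out}$ with the same endpoints. Choose a third such arc $w\subset P$.

The loop $uw^{-1}$ lies on $\partial X_{\rm in}=S^1\times\partial E_K$ and crosses $P$ exactly once. It therefore represents $\ell^{\pm1}\mu^re^n$ for some $r,n\in\Z$. The loop $wv^{-1}$ lies in $X_{\rm out}$. It follows that the loop $uv^{-1}\subset\partial\nu$ satisfies
\[
\psi(uv^{-1})=\psi(\ell)^{\pm1}\psi(\mu)^{m}
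\]
for some $m\in\Z$. Multiplying by a power of $\mu$, and inverting if necessary, we obtain $x\in\pi_1(\partial\nu)$ with $\psi(x)=\psi(\ell)=(\varphi(\ell),0)$. Then $\lk_T(x)=0$ and $\rho(\mu x)=\varphi(\mu\ell)=1$.
\end{proof}

\section{Luttinger surgery and the argument of Kotschick--Morgan--Taubes}

Let $T$ be a Lagrangian torus in a symplectic four-manifold $X$. A Weinstein neighbourhood identifies $\overline\nu$ with $T\times D^2$ in such a way that all the tori $T\times\{\mathrm{pt}\}$ are Lagrangian. Let $H\subset\pi_1(\partial\nu)$ be the fundamental group of one of these tori on the boundary. Then
\begin{equation}\label{eq:split}
\pi_1(\partial\nu)=\langle\mu\rangle\times H.
\end{equation}
We need two classical facts.

\begin{itemize}
\item (Luttinger \cite{Luttinger}; see also \cite[Section 2]{ADK}.) Let $y\in H$ be primitive and let $n\in\Z$. One can remove $\nu$ and glue in $T^2\times D^2$, with the boundary of the disc attached along $\mu y^n$, so that the resulting manifold has a symplectic form equal to the original one outside a neighbourhood of $T$.

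\item A closed symplectic four-manifold is not a connected sum of two manifolds that both have $b_2^+>0$. Indeed, the Seiberg--Witten invariants of such a sum vanish \cite{Witten}, whereas those of a symplectic manifold with $b_2^+>1$ do not \cite{TaubesSW}.
\end{itemize}

The covering argument in the next proof is taken from \cite{KMT}.

\begin{proposition}\label{obstruction}
Let $B$ be a smoothly embedded compact four-ball in a closed symplectic four-manifold $X$, and let $T\subset\Int B$ be a Lagrangian torus. If $\rho$ is a non-trivial homomorphism from $\pi_1(B\setminus T)$ to a finite group, then $\rho(\mu x)\ne1$ for all $x\in H$.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected. Suppose that $\rho(\mu x)=1$, and write $x=y^n$ with $y\in H$ primitive. Perform the corresponding Luttinger surgery inside $B$. The result is a closed symplectic manifold diffeomorphic to $X\#M$, where $M$ is obtained by the same surgery on $S^4=B\cup D^4$. The summand $X$ has its original orientation, and
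\[
\pi_1(M)=\pi_1(B\setminus T)/\langle\!\langle\mu x\rangle\!\rangle.
\]
Thus $\rho$ descends to $\pi_1(M)$. Its kernel defines a connected cover $\widetilde M$ of some finite degree $m\ge2$. The induced cover of $X\#M$ is symplectic, and it is diffeomorphic to
\[
X\,\#\,\bigl(\widetilde M\,\#\,(m-1)X\bigr).
\]
Since $X$ is symplectic, $b_2^+(X)\ge1$. So both summands have $b_2^+>0$, a contradiction.
\end{proof}

\section{Proof of Part (1) of Theorem \ref{main} and of Corollary \ref{cor}}

An overtwisted disc has an open neighbourhood $Y$ diffeomorphic to $\R^3$. Let $T\subset\R\times Y\cong\R^4$, $\rho$ and $x$ be given by Proposition \ref{torus}. Let $B$ be a round ball in $\R^4$ whose interior contains $\overline\nu$. Then $\pi_1(B\setminus T)=\pi_1(\R^4\setminus T)$.

Suppose that $B$ embeds symplectically in a closed four-manifold. We first show that $\lk_T$ vanishes on $H$. Otherwise there is $y\in H$ with $r=\lk_T(y)\ge1$. The reduction of $\lk_T$ modulo $r+1$ is then a non-trivial homomorphism to a finite group that kills $\mu y$, contrary to Proposition \ref{obstruction}.

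By \eqref{eq:split}, it follows that $H$ is exactly the kernel of $\lk_T$ on $\pi_1(\partial\nu)$. In particular $x\in H$. Now $\rho(\mu x)=1$ contradicts Proposition \ref{obstruction}. This proves Part (1). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A tight contact structure on $\R^3$ is standard \cite{ElR3}. Its symplectisation is the standard $\R^4$, whose bounded subsets embed in suitably scaled copies of $\mathbb{C}P^2$. The converse is Part (1) of Theorem \ref{main}.

(2) We show that the forms on $\R^4$ that contain a symplectic copy of $B$ make up an open and dense set. Openness follows from Moser's argument on a larger ball.

For density, take any symplectic form on $\R^4$ and a compact set $C$. Let $B_1$ be a round ball with $C\subset\Int B_1$. Let $B_2$ be a ball in the overtwisted symplectisation with $B\subset\Int B_2$. A hypersurface is locally a coordinate hyperplane in suitable Darboux coordinates. So we may choose Darboux charts at boundary points in which $B_1=\{y_1\le0\}$ and $B_2=\{y_1\ge0\}$. Join the two interiors along a small open three-disc in $\{y_1=0\}$. The result is symplectic, contains $B$, and is the image of a diffeomorphism from $\R^4$ that is the identity near $C$. The pulled-back form agrees with the given one near $C$.
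\end{proof}

\section{Periodic ends and the proof of Part (2) of Theorem \ref{main}}

A symplectic manifold is \emph{geometrically bounded} if it has a compatible almost complex structure whose metric is complete, has bounded sectional curvature, and has injectivity radius bounded away from zero. We use the following theorem of Gromov \cite{Gromov}; see also \cite{ALP,Chekanov}. In a geometrically bounded exact symplectic manifold, a closed exact Lagrangian cannot be displaced from itself by a compactly supported Hamiltonian isotopy.

\begin{proposition}\label{periodic}
Let $(B,\omega)$ be a compact symplectic ball. Suppose that $\Int B$ contains a closed exact Lagrangian $L$ that is displaced by a Hamiltonian isotopy with compact support in $\Int B$. Then there is no embedding $f\colon B\to\Int B$ with $f^*\omega=c\,\omega$ and $c>0$.
\end{proposition}

\begin{proof}
Suppose that $f$ exists. Comparing volumes gives $c<1$. For $n\ge0$ put $B_n=(B,c^{-n}\omega)$. Then $f$ is a symplectic embedding of $B_n$ into the interior of $B_{n+1}$. The direct limit $W$ is a symplectic manifold without boundary. It is an increasing union of balls, so it is contractible and its symplectic form is exact. Two primitives on $B_0$ differ by an exact form. Hence $L\subset B_0$ is exact in $W$, and it is still displaceable. To contradict Gromov's theorem, it suffices to show that $W$ is geometrically bounded.

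Choose a thin collar $U$ of $\partial B$ with $\overline U$ disjoint from $f(B)$. Choose a compatible almost complex structure near $\overline U$, transport it by $f$, and extend the two to a compatible structure $J$ on $B$. Then $f$ is $J$-holomorphic on $U$. Write
\[
W=B_0\cup A_1\cup A_2\cup\cdots,
\]
where $A_n$ is the copy of the compact shell $A=B\setminus\Int f(B)$ in $B_n$. The restrictions of $J$ to these pieces fit together smoothly, by the choice of $J$ on $U$ and $f(U)$.

If $g=\omega(\cdot,J\cdot)$, then the metric on $A_n$ is $c^{-n}g|_A$. The distance between the two boundary components of $A_n$ is therefore bounded below, so the metric is complete. For $n\ge2$, the region $A_{n-1}\cup A_n\cup A_{n+1}$ is isometric to $A_1\cup A_2\cup A_3$ with its metric multiplied by $c^{2-n}\ge1$. This gives a uniform bound on the curvature and a uniform positive lower bound on the injectivity radius.
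\end{proof}

We now prove Part (2). Give $S^3$ an overtwisted contact structure. By \cite{DRExact}, its symplectisation contains an exact Lagrangian torus $L$. Remove from $S^3$ a point that lies neither on the projection of $L$ nor on a chosen overtwisted disc. We obtain an overtwisted $Y\cong\R^3$ with $L\subset\R\times Y$.

Translation in the $\R$-direction multiplies the Liouville form by a constant. It therefore moves $L$ through exact Lagrangians, and eventually off itself. An exact Lagrangian isotopy extends to a compactly supported Hamiltonian isotopy, so $L$ is displaceable in $\R\times Y$.

Identify $\R\times Y$ with $\R^4$ so that the open unit ball contains $L$, the support of this isotopy, and the ball from Part (1). Let $V_s$ be the open ball of radius $s\ge1$, with the restricted form. By Part (1), no $V_s$ embeds in a closed symplectic four-manifold. Clearly $V_s\preceq V_t$ when $s\le t$.

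Suppose that $V_s\preceq V_t$ with $s>t$, and choose $u$ with $t<u<s$. After rescaling, the compact ball $\overline{V}_u\subset V_s$ embeds in $V_t$, and hence in its own interior. This contradicts Proposition \ref{periodic}. \qed

\begin{remark}
The same argument shows that no compact symplectic four-ball $B'$ contains a rescaled copy of every other one. Such a $B'$ would contain a rescaled copy of $\overline V_2$, and so would satisfy the hypothesis of Proposition \ref{periodic}. So would a slight enlargement $B''$ of $B'$, which therefore cannot embed in $B'$ at any scale.
\end{remark}

\section{Proof of Part (3) of Theorem \ref{main}}

The idea is to drag a Darboux ball along a Lagrangian isotopy of a small torus inside it, until the periods of the torus vanish. This is close in spirit to the toric examples in \cite{Zung,CV}. The flux of isotopies of almost toric fibres was studied systematically by Shelukhin--Tonkonog--Vianna \cite{STV}.

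Let $X$ be the product of spheres of areas $a<b<2a$, and put $\delta=b-a$, so that $0<\delta<a$. The moment polygon of $X$ is $[0,a]_x\times[0,b]_y$. Perform a nodal trade at the corner $(a,b)$; see \cite[Section 6]{Symington}. This gives an almost toric fibration of $X$ whose base diagram is the same rectangle with one node. The node lies on the line $y-x=\delta$, and is joined to the corner by a short cut along that line.

Away from the cut, $x$ and $y$ are action coordinates. When continued across the cut, they are transformed by the shear
\[
\Phi(x,y)=(x,y)+(y-x-\delta)\,(1,1)
\]
or by its inverse, according to the direction of crossing. The point $q_1=(\delta,\delta)$ lies in the interior of the rectangle and off the cut, and
\[
\Phi(q_1)=(0,0).
\]

Let $U$ be the open Darboux ball over a small triangle at the corner $(0,0)$, and let $q_0$ be an interior point of this triangle. The two coordinate circles of the fibre over $q_0$ bound discs $D_1,D_2\subset U$, whose areas are the two coordinates of $q_0$.

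Choose a path from $q_0$ to $q_1$ in the interior of the base that avoids the node and crosses the cut once, in the direction corresponding to $\Phi$. The fibres over this path form an isotopy of Lagrangian tori. Extend it to a smooth isotopy $h_\tau$, $\tau\in[0,1]$, of $X$. Then $V=h_1(U)$ is diffeomorphic to $\R^4$ and contains the fibre $T_1$ over $q_1$.

By Stokes' theorem, the area of $h_1(D_i)$ is the area of $D_i$ plus the area swept out by $\partial D_i$. By the definition of action coordinates, the swept area is the change in the $i$-th coordinate as it is continued along the path. Therefore
\[
\Bigl(\int_{h_1(D_1)}\omega,\ \int_{h_1(D_2)}\omega\Bigr)=\Phi(q_1)=(0,0).
\]
The discs $h_1(D_i)$ lie in $V$, and their boundaries generate $H_1(T_1)$. So every primitive of $\omega|_V$ has vanishing periods on $T_1$, which is thus exact in $V$. By Gromov's theorem, $V$ does not embed in the standard $\R^4$. \qed

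\end{document}
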